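\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\GL}{GL}
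\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\Char}{CC}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\newcommand{\CFb}{\overline{\CF}}

\title{Borel Regulators as Derived Motivic Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a field of characteristic zero and let $K(\Var_k)$ be the Grothendieck spectrum of $k$-varieties. The action of $\GL_r(k)$ on affine space defines a homomorphism $J$ from Quillen's group $K_n(k)_\Q$ to $K_n(\Var_k)_\Q[\Lb^{-1}]$. Its image is killed by the derived $\ell$-adic zeta function and by the realization in Voevodsky's motives. We construct derived motivic measures of a different kind which detect it. When $k$ is a number field we prove that $J$ is injective in degrees $4s-1$ and zero in all other positive degrees, so that the Borel regulators in degrees $4s-1$ are cut-and-paste invariants. For every $k$ we prove that the Bloch group embeds rationally in $K_3(\Var_k)$. It follows that a closed hyperbolic $3$-manifold has a class in $K_3(\Var_\CC)_\Q$ which determines it up to scissors congruence.
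\end{abstract}

\maketitle

\section{Introduction}

A motivic measure is an invariant of varieties which is additive under cutting, or equivalently a homomorphism out of the Grothendieck ring $K_0(\Var_k)$. Zakharevich \cite{Z1} and Campbell \cite{Ca} realized this ring as $\pi_0$ of a spectrum $K(\Var_k)$. A map out of this spectrum is called a \emph{derived motivic measure}. Campbell, Wolfson and Zakharevich \cite[\S1]{CWZ} asked what the higher groups $K_n(\Var_k)$ know about arithmetic and geometry, and they proposed derived measures as the way to find out. The main examples so far are
\begin{enumerate}
\item the set of rational points, when $k$ is finite \cite{Ca,Z1};
\item compactly supported singular and $\ell$-adic cohomology, the latter giving the derived zeta function \cite{CWZ};
\item the compactly supported motive and its realizations, due to Braunling, Groechenig and Nanavaty \cite{BGN} and to Lieber \cite{Li}.
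\end{enumerate}
In other directions, the dimension filtration relates $K(\Var_k)$ to birational automorphism groups \cite{Z2}, and presentations of $K_1(\Var_k)$ are given in \cite{KLMMS,Ng}.

The purpose of this paper is to show that $K(\Var_k)$ contains arithmetic which the cohomological measures cannot see. It comes from the simplest automorphisms there are, the linear ones.

From now on $k$ has characteristic zero. An action of a discrete group $\Gamma$ on a variety $Z$ gives homomorphisms
\[
  [Z]\colon H_n(\Gamma;\Q)\to K_n(\Var_k)_\Q .
\]
Take $\GL_r(k)$ acting on $\A^r$. Replacing $r$ by $r+1$ multiplies $[\A^r]$ by the class $\Lb$ of the affine line. So for $n>0$ the maps $\Lb^{-r}[\A^r]$, composed with the Hurewicz map, define
\[
  J\colon K_n(k)_\Q\to H_n(\GL(k);\Q)\to K_n(\Var_k)_\Q[\Lb^{-1}].
\]
This is an analogue for varieties of the topological $J$-homomorphism. Since $\GL_r(k)$ acts trivially on the motive of $\A^r$, the measures (2) and (3) vanish on these classes (Proposition~\ref{prop:invisible}).

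Recall the Chern character isomorphism \cite{Gi,Bl,Le}
\[
  \ch=(\ch_d)\colon K_n(k)_\Q\xrightarrow{\ \cong\ }\bigoplus_d H^{2d-n}(k,\Q(d)).
\]
We write $K_n^{(d)}(k)$ for the $d$-th summand. The map $\ch_d$ is defined on all of $H_n(\GL_r(k);\Q)$, by pairing with the Chern character of the standard representation. Let $u\colon\Q(0)\to\Bb$ be the injective hull of $\Q(0)$ among ind-objects of mixed Tate motives over $\Q$. Informally, changing coefficients along $u$ kills the higher $K$-theory of the prime field. Our main theorem is the following.

\begin{theorem}\label{thm:main}
For every $d\ge1$ there is a map of spectra $\mu_d\colon K(\Var_k)\to R_d$, where $\pi_nR_d=H^{2d-n}(\bar k,\Bb(d))$, such that for all $r$ and all $x\in H_n(\GL_r(k);\Q)$,
\[
  \mu_d\big([\A^r](x)\big)=\big(1+(-1)^d\big)\,d!\cdot u(\ch_d(x)).
\]
\end{theorem}

The vanishing for odd $d$ is forced, since $J$ itself is zero in odd weights (Proposition~\ref{prop:odd}). For number fields we therefore get a complete answer.

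\begin{theorem}\label{thm:number}
Let $k$ be an algebraic extension of $\Q$ and let $n>0$. Then $J$ is injective on $K_n(k)_\Q$ if $n\equiv3\pmod4$, and is zero otherwise. Injectivity persists after base change of varieties to any extension of $k$.
\end{theorem}

For a number field, $K_{4s-1}(k)$ has rank equal to the number of complex places. The covolume of its Borel regulator is, up to a rational factor, the leading coefficient of the Dedekind zeta function at $1-2s$ \cite{Bo}. Theorem~\ref{thm:number} says that this regulator factors through $K_{4s-1}(\Var_k)$. The classes found in these same degrees in \cite{CWZ} come from the topological $J$-homomorphism and are torsion.

In degree three we get a complete answer for all fields.

\begin{theorem}\label{thm:bloch}
For every field $k$ of characteristic zero, the kernel of $J$ on $K_3(k)_\Q$ is the Milnor $K$-group $K_3^M(k)_\Q$. In particular, the rational Bloch group of $k$ embeds in $K_3(\Var_k)_\Q$.
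\end{theorem}

This links cutting and pasting of varieties with cutting and pasting of polyhedra. Let $M$ be a closed oriented hyperbolic $3$-manifold, with a lift of its holonomy to $\SL_2(\CC)$. Then $\pi_1M$ acts on $\A^2$. Let $a(M)\in K_3(\Var_\CC)_\Q$ be the image of the fundamental class under $[\A^2]$.

\begin{corollary}\label{cor:hyp}
The class $a(M)$ is nonzero. If $a(M)=a(M')$, then $M$ and $M'$ have scissors congruent fundamental polyhedra, and hence the same volume.
\end{corollary}

Applied to function fields, the measures $\mu_d$ also detect the part of the Beilinson regulator which is not of Tate type (Proposition~\ref{prop:beilinson}). For curves the statement is as follows.

\begin{theorem}\label{thm:curves}
Let $X$ be a connected smooth projective curve over $\Q$ and let $d\ge2$ be even. If $x\in H^2(X,\Q(d))$ has nonzero Beilinson regulator, then $J(x)\ne0$ in $K_{2d-2}(\Var_k)_\Q[\Lb^{-1}]$ for every field $k\supset\Q(X)$.
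\end{theorem}

For example, Beilinson's classes on modular curves \cite{Be}, whose regulators are values of modular $L$-functions, give classes of infinite order in $K_{4s-2}(\Var_\CC)$.

\begin{remark}
For a general field and a general even weight $d$ we prove only that the kernel of $J$ on $K_n^{(d)}(k)$ lies in the kernel of $u$. We do not know whether it is always zero.
\end{remark}

We now describe the construction. The guiding example is the Miller--Morita--Mumford class $\int e(T)\ch_d(T)$ of a family of closed manifolds. Igusa \cite{Ig} showed that it is additive under gluing and is related to higher Reidemeister torsion. Up to a constant it is the integral, with respect to the Euler characteristic, of $c_1(\ell)^d$ over the space of tangent lines $\ell$. Tangent lines are not additive under cutting a variety into strata. Formal branches of curves are, because the generic point of a branch lies in exactly one stratum. So we integrate over branches.

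Two steps make this precise and homotopy coherent. First, a choice of coordinates turns the space of branches into a constructible function on a disjoint union of tori, by a formula in the style of A'Campo \cite{AC}. This function is strictly compatible with forgetting coordinates. Second, we integrate motivic cohomology classes against constructible functions by summing over the zeros of a generic logarithmic $1$-form. That these zeros compute Euler characteristics is the theorem of Franecki--Kapranov \cite{FK} and Huh \cite{Hu}. The idea of discarding objects invariant under a subtorus comes from Gabber--Loeser \cite{GL}. The admissible forms vary in the complement of a rational hyperplane arrangement, and $\Bb$ serves to make that complement behave like a point.

The paper is organized as follows. Section~\ref{sec:prelim} collects what we need about $K(\Var_k)$ and about motives. Section~\ref{sec:euler} constructs the Euler integral and Section~\ref{sec:branches} the branch function. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:classes} deduces the other results. Section~\ref{sec:questions} lists some open questions.

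\begin{notation}
Varieties are reduced, separated and of finite type. Homology, cycles and motives have rational coefficients. We write $\chi$ for the compactly supported Euler characteristic and $\CF(X)$ for the $\Q$-valued constructible functions on $X$. For any morphism $f$, the pushforward $f_*$ on $\CF$ is integration with respect to $\chi$ along geometric fibers. It is functorial and commutes with base change \cite{Ke}.
\end{notation}

\section{$K$-Theory and Motives}\label{sec:prelim}

\subsection{Additive Classes}
Let $\mc G$ be the groupoid of $k$-varieties and piecewise isomorphisms, symmetric monoidal under disjoint union. The space $\Omega^\infty K(\Var_k)$ is the group completion of $B\mc G$ \cite{KLMMS}; the models of \cite{Z1} and \cite{Ca} are compared in \cite{CZ}. Thus $[Z]$ is defined for any action of $\Gamma$ by piecewise automorphisms, and it is additive for invariant partitions of $Z$.

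\begin{lemma}\label{lem:additive}
Let $R$ be a rational spectrum and let $\theta\in R^0(B\mc G)$ satisfy $\sqcup^*\theta=\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta$ on $B\mc G\times B\mc G$. Then $\theta$ is the restriction of a map of spectra $K(\Var_k)\to R$.
\end{lemma}

\begin{proof}
The class $\theta$ is a graded map $H_*(B\mc G)\to\pi_*R$, and the hypothesis says that it is a derivation with respect to the augmentation. It therefore extends to a derivation on $H_*(B\mc G)[\pi_0^{-1}]$, which is $H_*(\Omega^\infty K(\Var_k))$ by the group completion theorem. A derivation factors through the indecomposables, which are $K_*(\Var_k)_\Q$. Every graded map $K_*(\Var_k)_\Q\to\pi_*R$ comes from a map of spectra.
\end{proof}

\begin{definition}
A \emph{piecewise function} on $Z$ is a function which is regular on each member of some finite partition of $Z$ into locally closed subvarieties. A \emph{chart} on $Z$ is a finite family $f=(f_i)_{i\in I}$ of piecewise functions such that $f\colon Z\to\A^I$ has finite fibers. Let $\mc C$ be the category of varieties with a chart. A morphism $(Z',f')\to(Z,f)$ is a piecewise isomorphism $h\colon Z'\to Z$ together with an injection $\iota\colon I\to I'$ such that $f'_{\iota(i)}=f_i\circ h$.
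\end{definition}

\begin{lemma}\label{lem:charts}
The map $B\mc C\to B\mc G$ is an equivalence.
\end{lemma}

\begin{proof}
The category $\mc C$ is fibered over the groupoid $\mc G$, with fiber the category of charts on $Z$. A partition of $Z$ into affine varieties gives a chart $f^0$. Concatenation gives natural morphisms $f\leftarrow(f,f^0)\to f^0$, so the fiber is contractible.
\end{proof}

\subsection{The Coefficients}
For a field $F$ of characteristic zero, let $\DM(F)$ be the stable $\infty$-category of Voevodsky motives with rational coefficients \cite{CD}. We write $M(X)$ for the motive of $X$ and $H^i(F,N)$ for $\Hom(\Q(0),N_F[i])$.

\begin{lemma}\label{lem:basechange}
For $N\in\DM(F)$ and any extension $F'/F$, the map $H^i(F,N)\to H^i(F',N)$ is injective.
\end{lemma}

\begin{proof}
By continuity, a class which dies over $F'$ dies on some nonempty smooth $F$-variety. Restrict to a closed point and apply the transfer.
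\end{proof}

Mixed Tate motives over $\Q$ form an abelian category $\MT(\Q)$ with a weight filtration and simple objects $\Q(a)$, and its Ext groups agree with those computed in $\DM(\Q)$ \cite[\S1]{DG}. Let $u\colon\Q(0)\to\Bb$ be an injective hull in the category of ind-objects. We regard $\Bb$ as an object of $\DM(\Q)$, the colimit of its subobjects of finite length. Since $\Bb$ is injective with socle $\Q(0)$,
\begin{equation}\label{eq:B}
  \RHom(\Q(0),\Bb)=\Q,\qquad \RHom(\Q(0),\Bb(a))=0\quad\text{for }a\ne0 .
\end{equation}
By the weight filtration, all simple subquotients of $\Bb/\Q(0)$ are of the form $\Q(-a)$ with $a\ge1$. For $N\in\DM(k)$ put
\[
  \Hb(N)=\RHom_{\DM(k)}(\Q(0),N\otimes\Bb_k).
\]

Let $\mc H$ be the full subcategory of $\Q$-schemes whose objects are the complements of finitely many linear hyperplanes in a finite-dimensional vector space. The next lemma says that, with coefficients in $\Bb$, these schemes have a natural base point.

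\begin{lemma}\label{lem:basepoint}
There is a map $\RHom(M(V_k),N)\to\Hb(N)$, natural in $V\in\mc H$ and $N\in\DM(k)$, which is induced by $u$ when $V$ is a point.
\end{lemma}

\begin{proof}
By the Gysin triangle and induction on the number of hyperplanes, the fiber of $M(V)\to\Q(0)$ is an iterated extension of shifts of objects $\Q(a)$ with $a>0$. By \eqref{eq:B}, the natural map $\RHom(\Q(0),M(V)\otimes\Bb)\to\RHom(\Q(0),\Bb)$ is an equivalence. Take the limit over $\mc H$. We find that $u$ lifts to a natural transformation from the constant functor $\Q(0)$ to $M(-)\otimes\Bb$. Given $M(V_k)\to N$, tensor it with $\Bb_k$ and precompose with this transformation.
\end{proof}

By taking filtered colimits, the lemma extends to affine schemes which are cofiltered limits of objects of $\mc H$.

\begin{lemma}\label{lem:kernel}
Let $d$ be even, and suppose that $H^0(k,\Q(a))=0$ for $0<a<d$. Then $u\colon H^1(k,\Q(d))\to H^1(k,\Bb(d))$ is injective.
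\end{lemma}

\begin{proof}
Let $N\in\MT(\Q)$ have only simple subquotients $\Q(a)$ with $a<d$. We claim that $H^0(\Q,N)\to H^0(k,N)$ is onto. For simple $N$ this follows from the hypothesis. For an extension $N'\to N\to N''$ it follows from the four lemma, because $H^1(\Q,N')\to H^1(k,N')$ is injective by Lemma~\ref{lem:basechange}. The claim passes to the colimit $N=(\Bb/\Q(0))(d)$.

The kernel of $u$ is the image of $H^0(k,N)$ under the boundary map. So it lies in the image of $H^1(\Q,\Q(d))=K_{2d-1}(\Q)_\Q$. This group is zero for even $d$ \cite{Bo}.
\end{proof}

\section{Euler Integration}\label{sec:euler}

In Sections~\ref{sec:euler}--\ref{sec:proof} the field $k$ is algebraically closed. This suffices for Theorem~\ref{thm:main}, since we can precompose with base change to $\bar k$.

\subsection{Critical Cycles}
For a smooth variety $X$ and $\varphi\in\CF(X)$, let $\Char(\varphi)$ be the characteristic cycle, a conic Lagrangian cycle on $T^*X$. We use the following standard facts \cite[Chapter IX]{KS}, \cite{Ke}. The map $\Char$ is linear, and $\Char(1_Z)=(-1)^{\dim Z}[T^*_ZX]$ for $Z\subset X$ smooth, closed and connected. If $h\colon X\to X'$ is a proper map of smooth varieties, with associated maps
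\[
  T^*X\xleftarrow{\ p\ }X\times_{X'}T^*X'\xrightarrow{\ q\ }T^*X',
\]
then $\Char(h_*\varphi)=q_*p^!\Char(\varphi)$ as cycles, where $p^!$ is the refined Gysin map.

We call a variety $U$ \emph{very affine} if it is smooth and connected and admits a closed embedding in a torus. There is then a functorial closed embedding $U\subset T_U$. Here $T_U$ is the spectrum of the group algebra $k[\mc O(U)^\times]$ with its two copies of $k^\times$ identified; as a variety it is a torus. Put
\[
  N_U=\Hom(\mc O(U)^\times/k^\times,\Q),\qquad A_U=\Spec\Sym_\Q N_U .
\]
The space $A_{U,k}$ parametrizes the invariant $1$-forms $\sum\xi_i\,d\log t_i$ on $T_U$, so that $T^*T_U=T_U\times A_{U,k}$.

\begin{definition}
For $\varphi\in\CF(U)\subset\CF(T_U)$, let $\Crit(\varphi)$ be the generic fiber of $\Char(\varphi)$ over $A_{U,k}$. It is a zero-cycle on $U$ over the function field of $A_{U,k}$.
\end{definition}

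For a morphism $f\colon U'\to U$, let $V_f\subset A_{U'}$ be the affine $\Q$-scheme obtained by inverting every $\rho\in N_{U'}$ with $f_*\rho\ne0$. For composable morphisms $U''\xrightarrow{g}U'\xrightarrow{f}U$ there is an inclusion $V_g\subset V_{fg}$. Also, pullback of forms $A_{U'}\to A_{U''}$ restricts to a map $V_f\to V_{fg}$. We write $\Cor$ for finite correspondences, extended to limits of smooth schemes by continuity.

\begin{proposition}\label{prop:crit}
Let $f$ and $g$ be as above.
\begin{enumerate}
\item For $\varphi\in\CF(U')$, the cycle $f_*\Crit(\varphi)$ is the generic fiber of a unique finite correspondence $z(\varphi,f)\in\Cor(V_{f,k},U)$.
\item For $\psi\in\CF(U'')$, the pullback of $z(\psi,fg)$ along $V_f\to V_{fg}$ is $z(g_*\psi,f)$.
\item If $U$ is a torus and $\varphi\in\CF(U)$ is invariant under a subtorus of positive dimension, then $\Crit(\varphi)=0$.
\end{enumerate}
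\end{proposition}

\begin{proof}
A finite correspondence is the closure of its generic fiber. This gives uniqueness, and it lets us replace $U'',U',U$ by their tori $T'',T',T$.

Let $h\colon W\to T'$ be a morphism from a smooth connected variety of dimension $n$. Choose a smooth completion $X$ of $W$ whose boundary $D=\bigcup D_j$ has simple normal crossings. Choose it so that the maps from $W$ to the tori under consideration extend to morphisms from $X$ to completions of these tori. Each $D_j$ defines $\rho_j\in N_{T'}$ by $t\mapsto\ord_{D_j}(t\circ h)$. Let $X_T$ be the complement of those $D_j$ with $f_*\rho_j\ne0$. It is the locus where all units of $T$ pull back to units, so it is the preimage of $T$, and $X_T\to T$ is proper.

The pullback of the universal invariant form on $T'$ is a section $\omega$ of $\Omega^1_X(\log D)$ on $X\times A_{T',k}$. Its residue along $D_j$ is the linear function $\rho_j$ on $A_{T'}$. Hence over $V_{f,k}$ the zero scheme of $\omega$ lies in $X_T\times V_{f,k}$. This zero scheme is proper over $V_{f,k}$. Its image in $T\times V_{f,k}$ is proper and affine over $V_{f,k}$, hence finite. Push forward $(-1)^n$ times the localized top Chern class of $\omega$ \cite[\S14.1]{Fu} to this image. The result has the dimension of the base, so it is a well-defined cycle, and it is a finite correspondence
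\[
  \zeta(h,f)\in\Cor(V_{f,k},T).
\]

We claim that its generic fiber is $f_*\Crit(h_*1_W)$. By functoriality of pushforward it is enough to treat $f=\mathrm{id}$. Inclusion and exclusion gives $\Char(1_W)=(-1)^n\sum_S[T^*_{D_S}X]$ on $T^*X$, where $D_S=\bigcap_{j\in S}D_j$. The sum is the zero scheme of the tautological section of $\Omega^1_X(\log D)$ on $T^*X$. Indeed, in local coordinates with $D=\{x_1\cdots x_a=0\}$ that section is the regular sequence $x_1\eta_1,\dots,x_a\eta_a,\eta_{a+1},\dots,\eta_n$. It pulls back to $\omega$. So the claim is the pushforward formula for $\Char$, applied to the proper map $X_T\to T$. The functions $h_*1_W$ span $\CF(T')$, which proves (1).

For (2), take $\psi=h_*1_W$ with $h\colon W\to T''$. The section $\omega$ for $h$ pulls back along $V_f\to V_{fg}$ to the section for $gh$. Localized Chern classes and proper pushforward commute with Gysin pullback along a morphism of smooth schemes \cite[\S\S6.6, 14.1]{Fu}. On finite correspondences this Gysin pullback is the usual one. So $\zeta(h,fg)$ pulls back to $\zeta(gh,f)$.

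For (3), write $U=S\times T$, where $S$ is the subtorus. We may take $W=S\times W'$ and $X=\bar S\times X'$ with $\bar S$ toric. For generic $\xi$, the component of $\omega$ along $\bar S$ vanishes nowhere.
\end{proof}

By (2), $\Crit(\psi)=0$ implies $\Crit(g_*\psi)=0$. Therefore
\[
  F(U)=\CF(U)/\ker(\Crit)
\]
is a covariant functor of $U$, and $z(\varphi,f)$ is defined for $\varphi\in F(U')$.

Let $\mc A$ be the category of arbitrary disjoint unions of very affine varieties. Extend $F$, $N$ and $\Cor(V,-)$ to $\mc A$ by direct sums, and define $V_f$ from $N$ as before. Each $V_f$ is a cofiltered limit of objects of $\mc H$. Summing over the finitely many components on which $\varphi$ is nonzero defines $z(\varphi,f)$, and (2) continues to hold.

\subsection{The Euler Class of a Diagram}
\begin{proposition}\label{prop:euler}
Let $Y\colon\mc J\to\mc A$ be a functor from a small category. Let $\varphi=(\varphi_j)$ be a family of elements $\varphi_j\in F(Y_j)$ compatible with pushforward. There is a class
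\[
  e(Y,\varphi)\in\pi_0\lim_{j\in\mc J}\Hb(M(Y_j)),
\]
where the limit is a homotopy limit. It is linear in $\varphi$, and it is compatible with restriction along functors $\mc J'\to\mc J$ and with pushforward along natural transformations $Y\to Y'$. For the constant diagram $\Spec k$ and $\varphi=1$ it is the constant class $u$.
\end{proposition}

\begin{proof}
Let $\Tw(\mc J)$ be the twisted arrow category. Its objects are the arrows $v\colon j'\to j$, and its morphisms $v\to bva$ are the factorizations. Both $v\mapsto V_{Y(v)}$ and $v\mapsto Y_j$ are covariant functors on $\Tw(\mc J)$. Put
\[
  z_v=z(\varphi_{j'},Y(v))\in\Cor(V_{Y(v),k},Y_j).
\]
By Proposition~\ref{prop:crit}(2), $z_{bva}$ restricts to $z_{bv}$. By comparison of generic fibers, $z_{bv}$ restricts to $Y(b)_*z_v$. So $z$ is a natural transformation of functors from $\Tw(\mc J)$ to finite correspondences, that is, an element of the end of $\Cor(V_{\bullet,k},Y_\bullet)$.

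Apply the natural maps
\[
  \Cor(V_k,Y)\to\RHom(M(V_k),M(Y))\to\Hb(M(Y)),
\]
the second of which comes from Lemma~\ref{lem:basepoint}. The last term does not depend on $V$, so its end is the limit of $\Hb(M(Y_j))$ over $\Tw(\mc J)$. The target functor $\Tw(\mc J)\to\mc J$ is homotopy initial, because its comma category over $j$ deformation retracts onto $(\mc J/j)^{\mathrm{op}}$. So this limit is the limit over $\mc J$, and we obtain $e(Y,\varphi)$.

Linearity, restriction and the value on a point are clear from the construction. For pushforward, apply the construction to the diagram on $\mc J\times[1]$ defined by $Y\to Y'$.
\end{proof}

Put $R_d=\Hb(\Q(d)[2d])$. A map $\alpha\colon\operatorname{colim}_{\mc J}M(Y)\to\Q(d)[2d]$ sends $e(Y,\varphi)$ to a class
\[
  \int_\varphi\alpha\ \in\ R_d^0(B\mc J),
\]
which we call the \emph{Euler integral} of $\alpha$.

\subsection{Projective Space}
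Let a discrete group $\Gamma$ act on a smooth variety $X$. Let $\mc S(X)$ be the poset of finite partitions of $X$ into very affine locally closed subvarieties, with arrows from finer to coarser partitions. It is cofiltered, so $B(\Gamma\ltimes\mc S(X))\simeq B\Gamma$. Sending a partition to the disjoint union of its pieces gives a diagram $\Gamma\ltimes\mc S(X)\to\mc A$. It maps equivariantly to $X$, and the constant function $1$ is a compatible family on it. So for every equivariant class $\alpha\in H^{2d}_\Gamma(X,\Q(d))$ we obtain
\[
  \int_X\alpha\ \in\ R_d^0(B\Gamma).
\]

Suppose that $\pi\colon X'\to X$ is equivariant and that all its fibers have Euler characteristic $a$. Then
\begin{equation}\label{eq:fubini}
  \int_{X'}\pi^*\alpha=a\int_X\alpha .
\end{equation}
To see this, compute both sides on the cofiltered poset of pairs of partitions for which $\pi$ maps pieces into pieces. There $\pi$ is a natural transformation with $\pi_*1=a$.

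\begin{proposition}\label{prop:projective}
Let $E=k^r$ and $\Gamma=\GL_r(k)$. Let $h$ be the equivariant first Chern class of the tautological line bundle on $\Pb(E)$. Then $\int_{\Pb(E)}h^d=d!\cdot u(\ch_d(E))$.
\end{proposition}

\begin{proof}
We use the Weyl group argument familiar from the Becker--Gottlieb transfer \cite{BG}. Let $X$ be the variety of decompositions $E=L_1\oplus\dots\oplus L_r$ into lines, and put $h_i=c_1(L_i)$. Then $\sum_ih_i^d=d!\,\ch_d(E)$. The variety $X$ is an affine bundle over the flag variety, so $\chi(X)=r!$. Each map $L_i\colon X\to\Pb(E)$ has fibers of Euler characteristic $(r-1)!$. Apply \eqref{eq:fubini} to these $r$ maps and to $X\to\Spec k$:
\[
  r\cdot(r-1)!\int_{\Pb(E)}h^d=\sum_i\int_Xh_i^d=r!\,d!\cdot u(\ch_d(E)).\qedhere
\]
\end{proof}

\section{The Branch Function}\label{sec:branches}

\subsection{Branches at Infinity}
Let $T$ be a split torus and $S$ a variety, both over an extension of $k$. A constructible function on $S\times T$ is \emph{negligible} if it is a sum of functions each of which is invariant under some subtorus of $T$ of positive dimension. Write $\CFb(S\times T)$ for the quotient of $\CF(S\times T)$ by the negligible functions. Over $k$, Proposition~\ref{prop:crit}(3) gives a map $\CFb(T)\to F(T)$.

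\begin{lemma}\label{lem:negligible}
Let a torus $G$ of positive dimension act freely on a variety $P$, and let $\psi\in\CF(P)$ be invariant. Let $P\to S\times T$ be equivariant for a homomorphism $G\to T$ and the trivial action on $S$. Then the pushforward of $\psi$ is negligible.
\end{lemma}

\begin{proof}
If $G\to T$ is nontrivial, the pushforward is invariant under its image. Otherwise $G$ acts freely on each fiber, and the pushforward is zero.
\end{proof}

In particular, pushforward along maps of $S$ and along homomorphisms of tori is defined on $\CFb$. For a nonzero cocharacter $m$ of $T$, let $T/m$ be the quotient of $T$ by the image of $m$.

Let $W$ be a smooth variety over an algebraically closed extension of $k$, with a morphism to $T$. Choose a smooth completion $X$ with simple normal crossings boundary $\bigcup D_j$. Let $D_j^\circ$ be the complement in $D_j$ of the other components. As before, orders of vanishing along $D_j$ define a cocharacter $\rho_j$ of $T$. If $\rho_j\ne0$, the characters of $T/\rho_j$ are units along $D_j^\circ$, so there is a morphism $D_j^\circ\to T/\rho_j$. For $m\ne0$ define
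\begin{equation}\label{eq:beta}
  \beta_m(W)=\sum_{j:\ \rho_j=m}(D_j^\circ\to T/m)_*1\ \in\ \CFb(T/m).
\end{equation}
A point of $D_j^\circ$ stands for the branches which cross $D_j$ transversally at that point. The cocharacter $m$ records the orders of the coordinates along such a branch, and the point of $T/m$ records their leading coefficients.

\begin{proposition}\label{prop:beta}
The class $\beta_m(W)$ does not depend on $X$. It extends uniquely to all varieties with a piecewise morphism to $T$ so as to be additive for partitions. If $W\to T$ factors through a homomorphism $p\colon T'\to T$, then
\begin{equation}\label{eq:betapush}
  \beta_m(W\to T)=\sum_{m':\ p(m')=m}p_*\beta_{m'}(W\to T').
\end{equation}
\end{proposition}

\begin{proof}
By weak factorization \cite[Theorem 0.3.1]{AKMW}, two choices of $X$ are connected by blow-ups and blow-downs along smooth connected centers $C$ which lie in the boundary and have normal crossings with it. Consider one such blow-up. Let $\Lambda$ be the nonempty set of $j$ with $C\subset D_j$, and let $C^\circ$ be the complement in $C$ of the other components. The exceptional divisor $D_0$ has cocharacter $\rho_0=\sum_{j\in\Lambda}\rho_j$. Its open part $D_0^\circ$ is an affine space bundle over
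\[
  P=\Big(\prod_{j\in\Lambda}\big(\mc N_j|_{C^\circ}\smallsetminus0\big)\Big)\Big/\Gm ,
\]
where $\mc N_j$ is the normal bundle of $D_j$ and the product is taken over $C^\circ$. Near $C^\circ$, each character of $T$ is a unit times a monomial in local equations for the $D_j$, $j\in\Lambda$. So if $\rho_0\ne0$, the map $D_0^\circ\to T/\rho_0$ factors through a map from $P$ which is equivariant for the torus $\Gm^\Lambda/\Gm$.

If $|\Lambda|\ge2$, the old varieties $D_j^\circ$ are unchanged, and the new term is negligible by Lemma~\ref{lem:negligible}. If $\Lambda=\{j\}$, then $\rho_0=\rho_j$ and $P=C^\circ$. In this case $D_j^\circ$ loses $C^\circ$, and the new term restores it. This proves independence of $X$.

Let $W'\subset W$ be smooth, closed and of positive codimension. Choose $X$ so that the closure $X'$ of $W'$ is smooth and has normal crossings with the boundary. Then $X'$ computes $\beta_m(W')$, and the blow-up of $X$ along $X'$ computes $\beta_m(W\smallsetminus W')$. In the blow-up the exceptional divisor has cocharacter zero, and $D_j^\circ$ is replaced by $D_j^\circ\smallsetminus X'$. Hence $\beta_m(W)=\beta_m(W')+\beta_m(W\smallsetminus W')$. Smooth varieties, modulo these relations and additivity for disjoint unions, present the Grothendieck group of varieties over $T$ \cite[\S\S3, 5]{Bi}. This gives the extension. Formula \eqref{eq:betapush} follows by using the same $X$ on both sides.
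\end{proof}

We also need $\beta_m$ in families.

\begin{lemma}\label{lem:family}
An element of $\CFb(S\times T)$ is determined by its restrictions to the geometric points of $S$. Given a piecewise morphism $W\to S\times T$, there are elements $\beta_m(W/S)\in\CFb(S\times T/m)$, zero for all but finitely many $m$, which restrict to $\beta_m(W_s)$ at every geometric point $s$.
\end{lemma}

\begin{proof}
Suppose that a function is negligible over the geometric generic point of a component of $S$. All subtori of $T$ are defined over $\Q$, so averaging over a finite Galois group shows that the function is negligible over the generic point itself. It is then negligible over an open neighborhood. Noetherian induction gives the first statement.

For the second, partition the generic fiber of $W$ into smooth varieties which map regularly to $T$, and choose completions as above. These spread out to relative normal crossings completions over an open subset of $S$. There formula \eqref{eq:beta} defines the required elements. Again conclude by Noetherian induction.
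\end{proof}

We write $\int_{s\in S}\beta_m(W_s)\,d\chi\in\CFb(T/m)$ for the pushforward of $\beta_m(W/S)$.

\subsection{All Branches}
Formula \eqref{eq:beta} sees only the branches along which some coordinate has a zero or a pole. To see the others, we translate the coordinates and integrate over all translations.

Let $f=(f_i)_{i\in I}$ be any finite family of piecewise functions on $Z$. For $\Lambda\subset I$ and $x\in\A^I$ put
\[
  Z_{\Lambda,x}=\{z\in Z:\ f_i(z)\ne x_i\text{ for }i\in\Lambda,\ \ f_i(z)=x_i\text{ for }i\notin\Lambda\}.
\]
These form a constructible family over $\A^I$, which maps to $\Gm^\Lambda$ by $(f_i-x_i)_{i\in\Lambda}$. A nonzero vector $m\in\Z^I$ with support $\Lambda$ is a cocharacter of $\Gm^\Lambda$. Put $T_m=\Gm^\Lambda/m$.

\begin{definition}
The \emph{branch function} of $(Z,f)$ has components
\[
  \Phi_m(Z,f)=\int_{x\in\A^I}\beta_m(Z_{\supp m,\,x})\,d\chi\ \in\ \CFb(T_m),\qquad m\in\Z^I\smallsetminus\{0\}.
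\]
\end{definition}

Only finitely many components are nonzero, and each is additive for partitions of $Z$. The next proposition is the strict compatibility on which the construction rests.

\begin{proposition}\label{prop:forget}
Let $g$ be one more piecewise function on $Z$. For $m\in\Z^I\smallsetminus\{0\}$,
\[
  \Phi_m(Z,f)=\sum_{e\in\Z}(T_{(m,e)}\to T_m)_*\,\Phi_{(m,e)}(Z,(f,g)).
\]
\end{proposition}

\begin{proof}
Let $\Lambda=\supp m$ and $T=\Gm^\Lambda$, and let $p\colon T\times\Gm\to T$ be the projection. By Lemma~\ref{lem:family}, it suffices to prove the identity before integrating over $x$, at a single geometric point $x$ of $\A^I$. Put $W=Z_{\Lambda,x}$. By additivity we may assume that $W$ is smooth and connected and that all the functions are regular on it.

For a geometric point $c$ of $\A^1$, let $W_c=\{g=c\}$ and $W^c=\{g\ne c\}$. Map $W^c$ to $T\times\Gm$ with $g-c$ as the last coordinate. Proposition~\ref{prop:beta} gives
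\[
  \beta_m(W)=\beta_m(W_c)+\sum_{e\ne0}p_*\beta_{(m,e)}(W^c)+p_*\beta_{(m,0)}(W^c).
\]
Integrate over $c\in\A^1$. The left side is unchanged, since $\chi(\A^1)=1$. On the right, the first term gives the summand $e=0$ of the proposition, and the sum gives the other summands. It remains to show that the last term integrates to zero.

Choose a completion $X$ of $W$ as in \eqref{eq:beta} on which $g$ extends to a morphism to $\Pb^1$. For each $c$, blowing up centers inside $g^{-1}(c)$ yields a completion of $W^c$ with simple normal crossings boundary. The function $g-c$ has nonzero order along every boundary component lying over $c$ or $\infty$. The remaining components are strict transforms of divisors $D_j$, and their open parts are $D_j^\circ\smallsetminus g^{-1}(c)$. Therefore
\[
  p_*\beta_{(m,0)}(W^c)=\sum_j\big(D_j^\circ\smallsetminus g^{-1}(c)\to T/m\big)_*1,
\]
where the sum is over those $j$ with $\rho_j=m$ and $D_j\not\subset g^{-1}(\infty)$. On these $D_j^\circ$ the function $g$ takes finite values. So each point of $D_j^\circ$ is counted for all $c\in\A^1$ but one. Since $\chi(\A^1\smallsetminus\mathrm{pt})=0$, the integral vanishes.
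\end{proof}

\subsection{Linear Charts}
Let $E=k^r$, regarded as the variety $\A^r$, and let $f$ be a family of linear forms spanning $E^*$. For nonempty $\Lambda\subset I$, the set $E_{\Lambda,0}$ is a $\Gm$-torsor over its image $P_\Lambda\subset\Pb(E)$. Let $1_\Lambda\in\Z^I$ be the indicator vector of $\Lambda$. The forms $f_i$ with $i\in\Lambda$ embed $P_\Lambda$ as a closed subvariety of $T_{\pm1_\Lambda}$. The nonempty $P_\Lambda$ form a partition of $\Pb(E)$ into very affine varieties.

\begin{proposition}\label{prop:linear}
We have $\Phi_{\pm1_\Lambda}(E,f)=1_{P_\Lambda}$, and all other components of $\Phi(E,f)$ vanish.
\end{proposition}

\begin{proof}
Multiplication by $\lambda\in\Gm$ identifies $E_{\Lambda,x}$ with $E_{\Lambda,\lambda x}$. So $\beta_m(E_{\Lambda,\lambda x})$ is the translate of $\beta_m(E_{\Lambda,x})$ by the image of $(\lambda,\dots,\lambda)$ in $T_m$. Partition $\A^I\smallsetminus\{0\}$ into pieces $\Gm\times S$ according to the first nonzero coordinate. The integral over each piece is negligible by Lemma~\ref{lem:negligible}. Hence only $x=0$ contributes.

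Write $E_{\Lambda,0}\cong P_\Lambda\times\Gm$ and complete it to $\bar P_\Lambda\times\Pb^1$. The divisors $\bar P_\Lambda\times\{0\}$ and $\bar P_\Lambda\times\{\infty\}$ have cocharacters $\pm1_\Lambda$ and open parts $P_\Lambda$. Every other boundary divisor has open part $D^\circ\times\Gm$, mapping equivariantly for $\Gm$, so its contribution is negligible.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Construction of the Measure}
Let $(Z,f)\in\mc C$. Call $m\in\Z^I$ \emph{admissible} if the functions $f_i$ with $m_i=0$ do not form a chart. An admissible vector is nonzero. If $m\ne0$ is not admissible, the varieties $Z_{\supp m,x}$ are finite, and so $\Phi_m(Z,f)=0$. Define
\[
  Y(Z,f)=\coprod_{m\text{ admissible}}T_m\ \in\ \mc A .
\]
For a morphism $(Z',f')\to(Z,f)$, restriction $\Z^{I'}\to\Z^I$ preserves admissibility. So the coordinate projections make $Y$ a functor $\mc C\to\mc A$. By Proposition~\ref{prop:forget}, applied one coordinate at a time, the images of the branch functions in $F(Y(Z,f))$ form a compatible family $\Phi$.

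We next define the Chern class of the tangent line of a branch. For $m$ with support $\Lambda$, let $\mc T_m$ be the simplicial scheme $[q]\mapsto\Gm^q\times\Gm^\Lambda$ given by the bar construction for the action of $\Gm$ through $m$. There are maps
\[
  T_m\leftarrow\mc T_m\to B\Gm,
\]
which commute strictly with coordinate projections. The left map is an equivalence on motives. Indeed, $\mc T_m$ maps to the \v Cech nerve of the split surjection $\Gm^\Lambda\to T_m$ by an isogeny of tori in each degree, and an isogeny of tori is an equivalence on rational motives. So the class $c_1^d$ on $B\Gm$ defines a map
\[
  c^d\colon\operatorname*{colim}_{\mc C}M(Y)\to\Q(d)[2d].
\]
Using Lemma~\ref{lem:charts}, we put
\[
  \theta_d=\int_\Phi c^d\ \in\ R_d^0(B\mc C)=R_d^0(B\mc G).
\]

We check the hypothesis of Lemma~\ref{lem:additive}. Let $\mc C_2$ be the category of triples $(Z_1,Z_2,f)$ with $f$ a chart on $Z_1\sqcup Z_2$. The proof of Lemma~\ref{lem:charts} gives $B\mc C_2\simeq B\mc G\times B\mc G$. A vector which is admissible for $Z_1$ or $Z_2$ is admissible for their union. So there are natural inclusions
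\[
  Y(Z_a,f|_{Z_a})\subset Y(Z_1\sqcup Z_2,f),\qquad a=1,2,
\]
compatible with $c^d$. The branch function of the union is the sum of the two branch functions. By Proposition~\ref{prop:euler}, $\sqcup^*\theta_d=\mathrm{pr}_1^*\theta_d+\mathrm{pr}_2^*\theta_d$. Hence $\theta_d$ extends to a map $\mu_d\colon K(\Var_k)\to R_d$.

\subsection{Its Value on Affine Space}
Let $E=k^r$ and $\Gamma=\GL_r(k)$. Let $\mc L\subset\mc C$ be the subcategory of linear charts on $E$ and linear isomorphisms. As in Lemma~\ref{lem:charts}, $B\mc L\simeq B\Gamma$. Under this equivalence $B\mc L\to B\mc G$ is the map given by the action on $\A^r$.

The partitions $(P_\Lambda)$ define a functor $\mc L\to\Gamma\ltimes\mc S(\Pb(E))$ over $\Gamma$. Let $P\colon\mc L\to\mc A$ be the resulting diagram $\coprod_\Lambda P_\Lambda$. The embeddings $P_\Lambda\subset T_{\pm1_\Lambda}$ give two natural transformations $i_\pm\colon P\to Y$. Proposition~\ref{prop:linear} says that
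\[
  \Phi|_{\mc L}=(i_+)_*1+(i_-)_*1 .
\]
Let $\Gm$ act on $E$ with weight $\pm1$. The natural maps $\Gm^\Lambda\leftarrow E_{\Lambda,0}\to E\smallsetminus\{0\}$ are then equivariant, where $\Gm$ acts on $\Gm^\Lambda$ through $\pm1_\Lambda$. Passing to bar constructions shows that $i_\pm^*c^d$ is the pullback of $(\pm h)^d\in H^{2d}_\Gamma(\Pb(E),\Q(d))$. By Propositions~\ref{prop:euler} and~\ref{prop:projective},
\[
  \theta_d|_{B\Gamma}=\big(1+(-1)^d\big)\int_{\Pb(E)}h^d=\big(1+(-1)^d\big)\,d!\cdot u(\ch_d(E)).
\]
Evaluating on $H_n(\Gamma)$ proves Theorem~\ref{thm:main}.\qed

\section{Quillen Classes in the $K$-Theory of Varieties}\label{sec:classes}

We return to an arbitrary field $k$ of characteristic zero.

\subsection{What Vanishes}
\begin{proposition}\label{prop:invisible}
For $n>0$ and $x\in H_n(\GL_r(k))$, the class $[\A^r](x)$ maps to zero under the singular and $\ell$-adic measures of \cite{CWZ} and under the motivic realization of \cite{BGN}.
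\end{proposition}

\begin{proof}
Restricted to $B\GL_r(k)$, each of these measures factors through the classifying space of the space of self-equivalences of the object attached to $\A^r$. That object is a shifted Tate twist of the unit. Its space of self-equivalences is discrete, and $\GL_r(k)$ acts trivially because it fixes the fundamental class. So the restriction is homotopic to a constant map.
\end{proof}

\begin{proposition}\label{prop:odd}
The homomorphism $J$ vanishes on $K_n^{(d)}(k)$ when $d$ is odd.
\end{proposition}

\begin{proof}
Let $E=k^r$ and $\Gamma=\GL_r(k)$. Since $\ch_d(E^*)=(-1)^d\ch_d(E)$, the inverse transpose acts on $K_n^{(d)}(k)$ by $(-1)^d$. So it suffices to prove that $[E]=[E^*]$ on $H_*(\Gamma)$.

Let $Q_a=\{(v,\xi)\in E\times E^*:\xi(v)=a\}$. Projection to $E$ cuts $Q_0$ into a copy of $E^*$ and a vector bundle $Q$ over $E\smallsetminus\{0\}$. It also exhibits $Q_1$ as a torsor under $Q$. We claim that $[Q_1]=[Q]$. Granting this, $[Q_0]-[Q_1]=[E^*]$. By symmetry the same difference equals $[E]$.

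To prove the claim, let $\Sigma$ be the $\Q$-vector space of piecewise sections of $Q$. The group $G=\Sigma\rtimes(\Gamma\times\Q^\times)$ acts piecewise on $Q$, with $\Q^\times$ scaling the fibers. A piecewise section of $Q_1$ identifies $Q_1$ with $Q$ in $\mc G$. The two actions of $\Gamma$ then become two homomorphisms $\Gamma\to G$ with the same composite to $\Gamma\times\Q^\times$. The central element $2\in\Q^\times$ acts on $H_q(\Sigma)=\bigwedge^q\Sigma$ by $2^q$, so $H_*(\Gamma\times\Q^\times;H_q(\Sigma))=0$ for $q>0$. Thus $G\to\Gamma\times\Q^\times$ is a homology isomorphism, and the two homomorphisms agree on homology.
\end{proof}

\subsection{Number Fields and the Bloch Group}
\begin{lemma}\label{lem:detect}
Let $d$ be even and $x\in K_n^{(d)}(k)$. If $J(x)$ vanishes over some extension $k'$ of $k$, then $u(\ch_d(x))=0$ in $H^{2d-n}(k,\Bb(d))$.
\end{lemma}

\begin{proof}
Represent $x$ by a class in $H_n(\GL_r(k))$. By hypothesis $[\A^{r+s}](x)=\Lb^s[\A^r](x)$ vanishes over $k'$ for some $s$. Apply Theorem~\ref{thm:main} over $k'$, and then Lemma~\ref{lem:basechange}.
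\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
For $k$ algebraic over $\Q$ and $d\ge1$, we have $K_{2d}(k)_\Q=0$ and $K_{2d-1}(k)_\Q=H^1(k,\Q(d))$; see \cite{Bo} and \cite[\S1]{DG}. In particular $H^0(k,\Q(a))=0$ for all $a>0$. For odd $d$ apply Proposition~\ref{prop:odd}. For even $d$ apply Lemmas~\ref{lem:detect} and~\ref{lem:kernel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bloch}]
We have $K_3(k)_\Q=K_3^{(2)}(k)\oplus K_3^{(3)}(k)$. The second summand is $K_3^M(k)_\Q$, and the first is isomorphic to the rational Bloch group \cite{Su}. Proposition~\ref{prop:odd} shows that $J$ kills the second. Since $H^0(k,\Q(1))=0$, Lemmas~\ref{lem:detect} and~\ref{lem:kernel} show that $J$ is injective on the first. By homological stability $H_3(\GL_r(k))=H_3(\GL(k))$ for large $r$, so $[\A^r]$ embeds $K_3^{(2)}(k)$ in $K_3(\Var_k)_\Q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
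Let $b(M)\in H^1(\CC,\Q(2))$ be the value of $\ch_2$ on the image of the fundamental class in $H_3(\SL_2(\CC))$. Theorem~\ref{thm:main} gives $\mu_2(a(M))=4u(b(M))$. By Lemma~\ref{lem:kernel}, $a(M)$ determines $b(M)$. Under Suslin's isomorphism with the rational Bloch group \cite{Su}, $b(M)$ is a fixed nonzero multiple of the Bloch invariant of $M$.

We now use three classical facts, all found in \cite{Du}. The scissors congruence group of hyperbolic $3$-space is uniquely divisible, and is the $(-1)$-eigenspace of complex conjugation on the pre-Bloch group of $\CC$. The Bloch invariant of $M$ projects to the class of a fundamental polyhedron. Polyhedra with the same class are scissors congruent. The second assertion follows, and the first holds because $M$ has positive volume.
\end{proof}

\subsection{Function Fields}
The Hodge realization \cite{Hub} is a tensor functor from geometric motives over $\Q$ to the derived category of mixed Hodge structures. Let $U$ be a smooth variety over $\Q$ and $x\in H^i(U,\Q(d))$. The realization of $x$ has a Betti class in $H^i(U(\CC),\Q(d))$. If this vanishes, the realization is an element
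\[
  \mathrm{reg}(x)\in\Ext^1(\Q(0),H),\qquad H=H^{i-1}(U(\CC),\Q(d)).
\]
The Beilinson regulator is obtained from it by extending scalars to $\mathbf R$. Let $H_{\mathrm{Tate}}\subset H$ be the largest mixed Tate substructure.

\begin{proposition}\label{prop:beilinson}
Let $U$ be connected, $d$ even and $i<2d$. Suppose that $J(x)$ vanishes over some field containing $\Q(U)$. Then, after replacing $U$ by a dense open subset, the Betti class of $x$ is zero and $\mathrm{reg}(x)$ maps to zero in $\Ext^1(\Q(0),H/H_{\mathrm{Tate}})$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:detect} and continuity, after shrinking $U$ the class $x$ dies in $H^i(U,B_0(d))$ for some subobject $\Q(0)\subset B_0\subset\Bb$ of finite length. Write $B_0$ also for its Hodge realization. Tensoring with $\Q(0)\to B_0$ is injective on Betti cohomology, so the Betti class vanishes. The class $\mathrm{reg}(x)$ dies in $\Ext^1(\Q(0),H\otimes B_0)$. It is therefore the boundary of a morphism $\Q(0)\to H\otimes(B_0/\Q(0))$. This is the same as a morphism $(B_0/\Q(0))^\vee\to H$, whose image lies in $H_{\mathrm{Tate}}$. So $\mathrm{reg}(x)$ comes from $\Ext^1(\Q(0),H_{\mathrm{Tate}})$.
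\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $U\subset X$ be any dense open subset and take $i=2$. The substructure $H_X=H^1(X(\CC),\Q(d))$ of $H$ is pure of odd weight, so it embeds in $H/H_{\mathrm{Tate}}$. The cokernel is a sum of copies of $\Q(d-1)$, which receives no nonzero map from $\Q(0)$. Hence $\Ext^1(\Q(0),H_X)$ injects into $\Ext^1(\Q(0),H/H_{\mathrm{Tate}})$. So $\mathrm{reg}(x)$ has nonzero image there for every $U$, and Proposition~\ref{prop:beilinson} gives $J(x)\ne0$.
\end{proof}

\section{Questions for Future Work}\label{sec:questions}

The object $\Bb$ enters only through Lemma~\ref{lem:basepoint}. It absorbs the rational numbers which arise as ratios of residues of logarithmic forms.

\begin{question}
Does $\mu_d$ lift along $u$ to a measure with values in ordinary motivic cohomology, satisfying the same formula? If so, the kernel of $J$ is exactly the odd-weight part of $K_n(k)_\Q$ for every field of characteristic zero.
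\end{question}

Proposition~\ref{prop:odd} concerns only linear actions.

\begin{question}
Is there a natural way to recover the odd-weight part of $K_*(k)_\Q$ from $K(\Var_k)$ using other automorphisms?
\end{question}

We used characteristic zero for resolution of singularities, for weak factorization, and for the pushforward of constructible functions. We used rational coefficients throughout.

\begin{question}
Is there an integral refinement of $\mu_2$ which detects the torsion in $K_3(\CC)$? Does Theorem~\ref{thm:main} hold in positive characteristic, where the higher $K$-groups of the prime field are already torsion?
\end{question}

\end{document}
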